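\documentclass[11pt]{amsart}

\usepackage[letterpaper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,d}
\newcommand{\sd}{\mathsf D}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}{\operatorname{span}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Optimal uniform regularity of ground states]
{The Optimal Uniform Regularity of Ground States of Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be the first Dirichlet eigenfunction of a bounded convex domain in
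$\R^n$, with $\max u=1$, and choose affine coordinates in which
$\{u>1/2\}$ is comparable to the unit ball.  We determine, in every
dimension, the critical H\"older exponent for estimates on $\nabla u$ that
are independent of the domain.  Define
\[
  \beta_2=2,\qquad
  \beta_n=\min_{2\leq j<n}\frac{2(1+\beta_j)}{n-j+3},\qquad
  \alpha_n=\min\{1,\beta_n\}.
\]
A uniform $C^{1,\alpha}$ bound on $\{u>1/2\}$ holds for all
$\alpha<\alpha_n$ and for no $\alpha>\alpha_n$.  The exponent equals $1$ up
to dimension five, then takes the values $5/6$, $5/7$, $5/8$,
$11/20,\ldots$, and is asymptotic to $2/n$.  Ground states of convex
potentials on $\R^{n-1}$ have the same critical exponent.  The proof
attaches to each length scale a convex function built from the heat kernel
and measures its sections with the Pr\'ekopa--Leindler inequality.  This
leads to a piecewise linear extremal problem whose value is $\beta_n$.
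Collapsing domains with nested creases show that the exponent is sharp.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded convex domain with first
Dirichlet eigenvalue $\lambda$.  Its ground state is the positive solution
of
\[
   -\Delta u=\lambda u\quad\hbox{in }\Omega,\qquad
   u\in H_0^1(\Omega),\qquad \max u=1,
\]
extended by zero.  The function $W=-\log u$ is convex \cite{BL}.  Put
$K=\{u>1/2\}$, and let $\|\cdot\|$ be the norm whose unit ball is a
translate of the John ellipsoid of $K$.  Second differences are written
\[
       \sd_\eta f(x)=f(x+\eta)+f(x-\eta)-2f(x).
\]

Estimates that hold for all convex domains are usually decided by
collapsing ones.  A recent instance is Deng's theorem \cite{Deng} that the
planar P\'olya functional lies between $\pi^2/24$ and $\pi^2/12$.  Its
lower bound comes from a uniform statement on the shape of the torsion
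function, and is approached on the triangles $0<y<\eps g(x)$, where $g$ is
a tent function.  On these triangles the rescaled torsion function tends
to $y(g(x)-y)/2$, which inherits the corner of $g$.  The ground state
behaves differently.  It concentrates near the altitude, and on the scale
of $K$ it smooths the corner out.  We ask how much of this smoothing
survives in an arbitrary collapse, which in $\R^n$ may involve $n$
unrelated length scales.

\begin{question}\label{q:main}
For which $\alpha>0$ is it true that
\begin{equation}\label{eq:main}
   \sd_\eta W(p)\leq C\|\eta\|^{1+\alpha}
   \qquad\hbox{whenever }u(p)\geq\tau\hbox{ and }\|\eta\|\leq c,
\end{equation}
with $c,C>0$ depending only on $n$, $\alpha$, and $\tau\in(0,1)$?
\end{question}

Since $W$ is convex, \eqref{eq:main} amounts to a $C^{1,\alpha}$ bound for
$u$ on $\{u\geq\tau\}$ in the affine coordinates that make $K$ round.
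Elliptic regularity theory gives no such bound, because the ellipticity
ratio of the equation in those coordinates is unbounded.

In the plane, Jerison \cite{Jerison} and Grieser and Jerison \cite{GJ}
found the length scale of $K$ and approximated $u$ through an ordinary
differential operator, and Beck \cite{Beck2} obtained second derivative
estimates near the maximum.  Beck also studied the size of $K$ for a class
of planar convex potentials \cite{Beck1} and the localization of $u$ in
higher dimensions \cite{Beck3}.  The refinements of log-concavity in
\cite{AC,CF} bound $D^2W$ from below, whereas \eqref{eq:main} is a bound
from above.  Jerison has conjectured a Harnack inequality for the Hessian,
namely that the matrices $D^2W(x)$, $x\in K$, are mutually comparable with
a dimensional constant.  This would give the exponent $\alpha=1$ on $K$.

Define
\begin{equation}\label{eq:beta}
  \beta_2=2,\qquad
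  \beta_n=\min_{2\leq j<n}\frac{2(1+\beta_j)}{n-j+3},\qquad
  \alpha_n=\min\{1,\beta_n\}.
\end{equation}
The sequence $\beta_n$ decreases.  Taking $j=2$ gives $\beta_n\leq6/(n+1)$,
and clearly $\beta_n\geq2/(n+1)$.  Taking $j$ near $\sqrt n$ then shows
that $n\beta_n\to2$.  The first values of $\alpha_n$ are
\[
\begin{array}{c|cccccc}
 n&2,3,4,5&6&7&8&9&10\\ \hline
 \alpha_n&1&5/6&5/7&5/8&11/20&22/45
\end{array}
\]

\begin{theorem}\label{thm:main}
Let $n\geq2$.  For every $0<\alpha<\alpha_n$, the estimate \eqref{eq:main}
holds for all bounded convex domains in $\R^n$.  For every
$\alpha>\alpha_n$ it is false, even when $p$ is the maximum point of $u$.
\end{theorem}

In particular, for $\alpha<\alpha_n$ the set $\{u>1-\eps\}$ contains a
translate of $c\,\eps^{1/(1+\alpha)}K$.  The examples also show that the
Hessian Harnack inequality fails when $n\geq6$.  Our method loses an
arbitrarily small power of $\|\eta\|$ and does not decide the endpoint
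$\alpha=\alpha_n$.  Thus it does not prove Jerison's conjecture for
$n\leq5$.

A convex potential counts as one additional dimension.

\begin{theorem}\label{thm:potential}
Let $V:\R^{n-1}\to[0,\infty)$ be convex and tend to infinity at infinity.
For $0<\alpha<\alpha_n$, the ground state of $-\Delta+V$, normalized to
have maximum $1$, satisfies \eqref{eq:main} in the norm defined by its own
half-level set, with constants independent of $V$.  This is false for
$\alpha>\alpha_n$.
\end{theorem}

\subsection{Discussion of the method of proof}

Second differences of $W$ are subsolutions for the diffusion conditioned
to stay in $\Omega$, except for a source produced by the curvature of
$\partial\Omega$.  We follow their averages from small balls to large ones.
At the scale $\rho$, the source is controlled by the second differences of
a single function $G=G_\rho$.  It is a marginal of a product of heat
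kernels, so it is exactly convex, and no adiabatic approximation is needed.

We then look for directions in which $G$ is almost affine.  The
Pr\'ekopa--Leindler inequality, applied to two separated pieces of
$\Omega$, produces such directions at most points.  To obtain them at the
prescribed point $p$, we use convexity in the opposite way: if they are
missing at $p$, they are missing on a whole section of $G$.  The volume of
that section is bounded below in terms of the flat directions already
found along the shorter axes of $K$.  This gives one inequality for each
axis, and \eqref{eq:beta} is the solution of the resulting extremal problem.
The extremal configurations dictate the examples.

The stochastic argument in Lemma~\ref{lem:interpolation} follows Borell's
approach to Brunn--Minkowski inequalities \cite{Borell}.
Lemma~\ref{lem:PL} is McCann's transport proof of the Pr\'ekopa--Leindler
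inequality \cite{McCann}.  We use it as a variational formula with a
nonnegative integrand, in the spirit of Ball, Barthe, and Naor \cite{BBN}.
The passage from thin domains to potentials is classical; see \cite{FS}.

\subsection{Organization of the paper}

Section~\ref{sec:classical} fixes notation and states the known results
that are used.  Section~\ref{sec:first} proves uniform bounds for first
derivatives and for the heat kernel.  The function $G$ is introduced in
Section~\ref{sec:G}, and its flat directions are found in
Section~\ref{sec:flat}.  Section~\ref{sec:proof} proves \eqref{eq:main}.
Section~\ref{sec:sharpness} treats potentials and constructs the examples.

\section{Classical inputs and notation}\label{sec:classical}

Ground states converge uniformly under Hausdorff convergence of convex
domains, so in proving \eqref{eq:main} we assume that $\Omega$ is smooth.
After a rigid motion,
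\[
  \|x\|^2=\sum_i\frac{x_i^2}{L_i^2},\qquad L_1\leq\cdots\leq L_n,
  \qquad E:=\{\|x\|\leq1\}\subset\overline K\subset nE.
\]
Euclidean balls are denoted by $B_r(z)$.  Let $E_r$ be the centered
ellipsoid with semiaxes $\min\{r,L_i\}$, and put
$\omega(r)=\prod_i\min\{r,L_i\}$.  Constants $c,C$, including those
implicit in $\lesssim$ and $\asymp$, never depend on $\Omega$.
Log-concavity gives $u\leq Ce^{-c\|x\|}$, and therefore
\begin{equation}\label{eq:volume}
   \int_{B_r(z)}(1+\|x\|^2)u^2\dd x\lesssim\omega(r)
   \qquad(z\in\R^n,\ r>0).
\end{equation}

Let $k_t$ be the kernel of $e^{t(\Delta+\lambda)}$ with Dirichlet
conditions, extended by zero.  By \cite{BL},
\begin{equation}\label{eq:kernel-concave}
   e^{|x-y|^2/4t}k_t(x,y)\quad\hbox{is log-concave on }\R^n\times\R^n.
\end{equation}
Write $k_t(x,y)=u(x)u(y)q_t(x,y)$ and $d\mu=u^2dx$.  Then $q_t$ is the
density, relative to $\mu$, of the Markov semigroup $P_t$ generated by
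$\Delta-2\nabla W\cdot\nabla$.  This diffusion never reaches
$\partial\Omega$.  Its synchronous coupling is contracting, because $W$ is
convex, so $|\nabla P_tf|\leq P_t|\nabla f|$.  Two standard consequences
are Wang's Harnack inequality \cite{Wang} and the reverse Poincar\'e
inequality; see \cite[Sections~4.7 and~5.6]{BGL}.  They read
\begin{equation}\label{eq:wang}
   (P_tf(x))^\gamma\leq P_t(f^\gamma)(y)
   \exp\frac{\gamma|x-y|^2}{4(\gamma-1)t}\qquad(f\geq0,\ \gamma>1)
\end{equation}
and $2t|\nabla P_tf|^2\leq P_t(f^2)$.  By duality, the latter gives
\begin{equation}\label{eq:reverse}
   \int|\nabla_x\log q_t(x,y)|^2q_t(x,y)\dd\mu(y)\leq\frac n{2t}.
\end{equation}
By \eqref{eq:kernel-concave}, $P_t(x,\cdot)$ has a log-concave density
relative to a Gaussian of covariance $2tI$.  It therefore satisfies
Gaussian concentration at the scale $\sqrt t$ \cite[Chapter~5]{BGL}.

\begin{lemma}[Pr\'ekopa--Leindler with equality]\label{lem:PL}
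Let $f_\pm\geq0$ be compactly supported functions on $\R^N$ with finite
positive integrals.  There are a map $\zeta:\R^N\to\R^N$ and a function
$J:\R^N\to[0,1]$ such that
\[
   \int\sqrt{g_+(x+\zeta(x))\,g_-(x-\zeta(x))}\,J(x)\dd x
   \leq\Bigl(\int g_+\int g_-\Bigr)^{1/2}
\]
for all Borel functions $g_\pm\geq0$, with equality for $g_\pm=f_\pm$.
\end{lemma}

\begin{proof}
Normalize $\int f_\pm=1$, and let $\nabla\psi$ be the Brenier map from
$f_-$ to $f_+$.  Parametrized by its midpoint, the graph of $\partial\psi$
is $\{(x-\zeta(x),x+\zeta(x)):x\in\R^N\}$, where $\zeta$ is a
$1$-Lipschitz gradient field.  Put $J_\pm=\det(I\pm D\zeta)$ and
$J=\sqrt{J_+J_-}\leq1$.  The maps $x\pm\zeta(x)$ are Lipschitz and
monotone, so their fibers are convex, and almost every value has at most
one preimage.  The area formula gives
$\int g_\pm(x\pm\zeta)J_\pm\leq\int g_\pm$, and Cauchy--Schwarz gives the
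inequality.  The area formula also shows that each of the functions
$f_\pm(x\pm\zeta)J_\pm$ is the density of the law of the midpoint.  Hence
equality holds for $f_\pm$.
\end{proof}

\section{First derivatives and heat kernel bounds}\label{sec:first}

For $1\leq k\leq n$ write $x=(x',x'')\in\R^{k-1}\times\R^{n-k+1}$.  Let
$\lambda^{(k)}$ be the infimum of the first Dirichlet eigenvalues of the
slices $\{x':(x',x'')\in\Omega\}$, with $\lambda^{(1)}=0$.

\begin{lemma}\label{lem:interpolation}
If $f\in H_0^1(\Omega)$ and $\int f^2=1$, then
\[
    2\lambda\leq\lambda^{(k)}+\int|\nabla'f|^2+8\int|\nabla''f|^2.
\]
\end{lemma}

\begin{proof}
The case $k=1$ is trivial.  Otherwise, by exhaustion, we may take for $f$
the positive minimizer of the right side on a smooth convex domain
compactly contained in $\Omega$.  Let $g$ be the $L^2$-normalized ground
state of a smooth convex domain compactly contained in a slice
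$\{x''=z''\}$.  For a Brownian motion $(\mathcal B',\mathcal B'')$,
consider the stationary solutions of
\begin{gather*}
 dX'=\sqrt2\,d\mathcal B'+2\nabla'\log f(X)\dd t,\qquad
 dX''=2\sqrt2\,d\mathcal B''+8\nabla''\log f(X)\dd t,\\
 dY=\sqrt2\,d\mathcal B'+2\nabla\log g(Y)\dd t.
\end{gather*}
They have laws $f^2dx$ and $g^2dx'$ and remain in their domains.  The
midpoint $M=\frac12(X+(Y,z''))$ stays in a compact subset of $\Omega$ and
satisfies $dM=\sqrt2\,d\mathcal B+b\dd t$, where
$b=(\nabla'\log f+\nabla\log g,\,4\nabla''\log f)$.  Since
$\Delta W=\lambda+|\nabla W|^2$, It\^o's formula gives
\[
  \frac d{dt}\mathbb EW(M)
  =\mathbb E\bigl[\lambda+|\nabla W|^2+b\cdot\nabla W\bigr]
  \geq\lambda-\frac12\int|\nabla g|^2-\frac12\int|\nabla'f|^2
       -4\int|\nabla''f|^2.
\]
The right side cannot be positive, because $W(M)$ is bounded.  Now take the
infimum over $g$ and $z''$.
\end{proof}

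We shall use the following consequence of convexity.  If $W\leq C$ on
$z+cE$, then the tangent plane inequality from $x$ to $z\pm cw/\|w\|$,
together with $W(x)\geq0$, gives
\begin{equation}\label{eq:tangent}
   |\partial_wu(x)|\lesssim\|w\|\bigl(u(x)+|(x-z)\cdot\nabla u(x)|\bigr).
\end{equation}

\begin{proposition}\label{prop:slices}
For $1\leq k\leq n$ one has $\lambda-\lambda^{(k)}\lesssim L_k^{-2}$.
Moreover, if $\|z\|\leq C$, then
\begin{equation}\label{eq:weighted}
   \int_{B_r(z)}(x_k-z_k)^2(\partial_ku)^2\lesssim\omega(r)\qquad(r>0).
\end{equation}
\end{proposition}

\begin{proof}
For Lipschitz $\chi$,
\begin{equation}\label{eq:IMS}
   \int|\nabla(\chi u)|^2=\lambda\int\chi^2u^2+\int|\nabla\chi|^2u^2.
\end{equation}
Subtracting the Poincar\'e inequality on the slices, we get
\[
   \int|\partial_k(\chi u)|^2
   \leq\int\bigl(|\nabla\chi|^2+(\lambda-\lambda^{(k)})\chi^2\bigr)u^2.
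\]
Take for $\chi$ the product of $x_k-z_k$ and a cutoff between $B_r(z)$ and
$B_{2r}(z)$.  By \eqref{eq:volume}, the first assertion for an index $k$
implies \eqref{eq:weighted} for that index.

Assume both assertions for all indices below $k$, and let $r=\sigma L_k$.
On $B_r(0)$, \eqref{eq:tangent} gives
\[
   |\nabla''u|\leq\frac C{L_k}\Bigl(u+\sum_{i<k}|x_i\partial_iu|\Bigr)
                  +C\sigma|\nabla''u|.
\]
Fix $\sigma=\sigma(n)$ so that the last term can be absorbed.  Then
$\int_{B_r(0)}|\nabla''u|^2\lesssim L_k^{-2}\omega(r)$.  Let $f=\chi u$,
where $\chi$ is a cutoff between $B_{r/2}(0)$ and $B_r(0)$.  Since
$\int f^2\gtrsim\omega(r)$, Lemma~\ref{lem:interpolation} and
\eqref{eq:IMS} yield $2\lambda\leq\lambda^{(k)}+\lambda+CL_k^{-2}$.
\end{proof}

In the next two lemmas, $u(z)\geq\tau$ and the constants depend on $n$ and
$\tau$.

\begin{lemma}\label{lem:room}
One has $u\geq c$ on $z+cE$.  For all $r>0$ and $w\in\R^n$,
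\begin{equation}\label{eq:fisher}
\begin{gathered}
  \int_{B_r(z)}u^2\asymp\int_{B_r(z)}u^3\asymp\omega(r),\\
  \int_{B_r(z)}\bigl((x-z)\cdot\nabla u\bigr)^2\lesssim\omega(r),\qquad
  \int_{B_r(z)}(\partial_wu)^2\lesssim\|w\|^2\omega(r).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We show by induction that $u\geq c$ on
$z+c(E\cap\spn(e_1,\ldots,e_k))$; the case $k=0$ is the hypothesis.  For
the step from $k-1$ to $k$, put
\[
   \varphi(x'')^2=\frac1{L_1\cdots L_{k-1}}\int u(x',x'')^2\dd x'.
\]
This function is continuous, log-concave, and compactly supported, and
$\varphi\leq C$.  By induction, $\varphi(z'')\geq c$.  Integrate the
identity $\frac12\Delta u^2=|\nabla u|^2-\lambda u^2$ in $x'$.
Cauchy--Schwarz and Proposition~\ref{prop:slices} give
\[
   -\Delta\varphi\leq(\lambda-\lambda^{(k)})\varphi\leq CL_k^{-2}
   \qquad\hbox{on }\{\varphi>0\}.
\]
Every point $y''$ lies on the boundary of a half-space on which
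$\varphi\leq\varphi(y'')$.  Let $d$ be the distance to this half-space,
divided by $L_k$.  On the slab $0<d<1$, the maximum principle gives
$\varphi\leq\varphi(y'')+Cd(2-d)$.  Thus $\varphi$ is $C/L_k$-Lipschitz,
and $\varphi\geq c$ at $z''\pm cL_ke_k$.  As $u\leq Ce^{-c\|x\|}$, the two
corresponding slices contain points $y_\pm$ with $u(y_\pm)\geq c$ and
$\|y_\pm\|\leq C$.  Taking the convex hull of $y_\pm$ and the set already
found completes the step.

The estimates \eqref{eq:fisher} now follow from \eqref{eq:volume},
\eqref{eq:weighted}, and \eqref{eq:tangent}.
\end{proof}

\begin{lemma}\label{lem:heat}
Let $t=r^2$ and $A\geq1$.  For $x,y\in\Omega$,
\begin{align}
 q_t(x,y)&\leq e^{CA^2}/\omega(r)
     &&\hbox{if }x,y\in B_{Ar}(z),\label{eq:q1}\\
 q_t(x,y)&\leq e^{CA}/\omega(r)
     &&\hbox{if }x\in B_r(z),\ y\in B_{Ar}(z),\label{eq:q2}\\
 q_t(x,y)&\asymp1/\omega(r)
     &&\hbox{if }x,y\in B_r(z).\label{eq:q3}
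\end{align}
If $x\in B_r(z)\cap\Omega$, then
\begin{equation}\label{eq:tail}
   P_t\bigl(x,\{y:|y-z|\geq Ar\hbox{ or }\|y\|>A^2\}\bigr)\leq Ce^{-cA^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $B=B_r(z)$.  Integrating \eqref{eq:wang} over $y\in B$, with
$\gamma=2$, gives $\mu(B)(P_{t/2}f(x))^2\leq e^{CA^2}\int f^2d\mu$ for
$x\in B_{Ar}(z)$.  This is \eqref{eq:q1} on the diagonal, and
$q_t(x,y)^2\leq q_t(x,x)q_t(y,y)$ gives the rest.  For \eqref{eq:q2}, do
the same with $\gamma=1+1/A$ and $f=q_{t/2}(\cdot,y)$.  Since
$\int f\dd\mu=1$, Jensen's inequality gives
\[
  \mu(B)q_t(x,y)^{\gamma}\leq e^{CA}\int f^\gamma\dd\mu
       \leq e^{CA}q_t(y,y)^{1/A},
\]
and \eqref{eq:q1} applies.

For a cutoff $\chi$ between $B_{r/2}(z)$ and $B$, the spectral theorem and
Jensen's inequality give
\begin{equation}\label{eq:jensen}
  \int\chi P_s\chi\dd\mu\geq\Bigl(\int\chi^2d\mu\Bigr)
  \exp\Bigl(-s\frac{\int|\nabla\chi|^2d\mu}{\int\chi^2d\mu}\Bigr)
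  \gtrsim\omega(r)\qquad(s\leq r^2).
\end{equation}
Hence $P_{t/2}1_B\geq c$ at some point of $B$, and by \eqref{eq:wang} at
every point.  For $y\in B$ and small $c'$, the set
$Y=\{q_{t/2}(\cdot,y)\geq c'/\omega(r)\}$ therefore satisfies
$P_{t/2}1_Y(y)\geq c/2$.  By \eqref{eq:wang}, $P_{t/2}1_Y\gtrsim1$ on $B$,
which proves the lower bound in \eqref{eq:q3}.

In particular $P_t(x,B)\geq c$, so Gaussian concentration bounds the
probability of $\{|y-z|\geq Ar\}$.  On the remaining part of the set in
\eqref{eq:tail}, use \eqref{eq:q2} and $u\leq Ce^{-c\|y\|}$.
\end{proof}

\section{A convex function at each scale}\label{sec:G}

From here to the end of Section~\ref{sec:proof}, fix $p$ with
$u(p)\geq\tau$.  By Lemma~\ref{lem:room} there is
$\kappa=\kappa(n,\tau)\in(0,1)$ such that $u\geq c$ on $p+8\kappa E$.  The
results of Section~\ref{sec:first} then apply uniformly to all centers in
this set.  Let $h>0$ be small; it will be the size of $\|\eta\|$.  Put
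\[
    A=(\log(1/h))^{2/3},
\]
and write $X\lessapprox Y$ for $X\leq Ce^{CA}Y$.  Thus $\lessapprox$ hides
a factor $h^{-o(1)}$, while $e^{-cA^2}$ is smaller than every power of $h$.

Fix a scale $\rho>0$, and set $s=(\rho/4A)^2$ and $\omega=\omega(\rho)$.
The quantity to be estimated is
\begin{equation}\label{eq:cost}
  \mathcal C_\rho(\eta)=\frac1\omega
  \iint_{B_{\rho/4}(p)^2}u(x)u(y)\,(k_s-k_s^\eta)(x,y)\dd x\dd y,
\end{equation}
where $k_s^\eta(x,y)=\sqrt{k_s(x+\eta,y+\eta)k_s(x-\eta,y-\eta)}\leq
k_s(x,y)$.  For $\bx=(x_1,\ldots,x_6)\in(\R^n)^6$ define
\begin{gather*}
 F(\bx)=k_{\rho^2}(x_1,x_2)^2\,k_{\rho^2}(x_2,x_3)\,k_s(x_3,x_4)\,
        k_{\rho^2}(x_4,x_5)\,k_{\rho^2}(x_5,x_6)^2,\\
 \Phi_z(\bx)=\prod_{i=1}^6\Bigl(1-\frac{|x_i-z|^2}{\rho^2}\Bigr)_+^4,
 \qquad Z(z)=\int\Phi_zF,\qquad G=-\log Z.
\end{gather*}
By Pr\'ekopa's theorem, $G:\R^n\to(-\infty,\infty]$ is convex.  If
$z\in p+4\kappa E$, then \eqref{eq:q3} shows that on $B_\rho(z)^6$
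\begin{equation}\label{eq:F-size}
  F(\bx)\asymp\omega^{-6}\,u(x_2)u(x_5)\,q_s(x_3,x_4)\prod_{i=1}^6u(x_i)^2.
\end{equation}
By \eqref{eq:fisher} and the argument for \eqref{eq:jensen},
\begin{equation}\label{eq:Z-size}
          Z\asymp\omega^{-1}\qquad\hbox{on }p+4\kappa E.
\end{equation}
The exponents in $F$ are chosen so that $x_3,x_4$ carry exactly the weight
$u^2$, as Lemma~\ref{lem:cost} requires, and every variable carries at
least two powers of $u$, as Lemma~\ref{lem:rigidity} requires.

\begin{lemma}\label{lem:cost}
If $|z-p|\leq\rho/4$, $\|z-p\|\leq\kappa$, and $\|\eta\|\leq\kappa$, then
\[
       \mathcal C_\rho(\eta)\lesssim\sd_\eta G(z)+A^4\|\eta\|^2.
\]
\end{lemma}

\begin{proof}
Let $F_\pm$ be $F$ with all six variables translated by $\pm\eta$.  Each
factor of $F$ is log-concave, so $F-\sqrt{F_+F_-}\geq F(1-k_s^\eta/k_s)$.
By \eqref{eq:F-size} and \eqref{eq:Z-size},
\begin{align*}
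  \mathcal C_\rho(\eta)&\lesssim\frac2{Z(z)}\int\Phi_z\bigl(F-\sqrt{F_+F_-}\bigr)
  =-\frac{\sd_\eta Z(z)}{Z(z)}
    +\frac1{Z(z)}\int\Phi_z\bigl(\sqrt{F_+}-\sqrt{F_-}\bigr)^2.
\end{align*}
The first term is at most $\sd_\eta G(z)$.  For the second, integration
along segments reduces the claim to
\begin{equation}\label{eq:F-fisher}
   \int_{B_\rho(z)^6}F(\partial_\eta\log F)^2\lesssim A^4\|\eta\|^2\omega^{-1}
   \qquad(z\in p+2\kappa E),
\end{equation}
where $\partial_\eta$ translates all variables simultaneously.

Let $t\in\{s,\rho^2\}$ and $\Psi=-\log k_t=W(x)+W(y)-\log q_t$.  Put
$z_\pm=z\pm\kappa\eta/\|\eta\|$.  By \eqref{eq:q1} and \eqref{eq:q3},
$\Psi(z_\pm,z_\pm)-\Psi(x,y)\leq CA^2$ for $x,y\in B_\rho(z)\cap\Omega$.
The tangent plane inequality for the convex function $\Psi$ therefore gives
\[
  |\partial_\eta\Psi|\lesssim\|\eta\|\bigl(A^2+|(x-z)\cdot\nabla W(x)|
     +|(y-z)\cdot\nabla W(y)|+\rho|\nabla\log q_t|\bigr).
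\]
Square this and integrate against \eqref{eq:F-size}.  The terms containing
$\nabla W$ are handled by \eqref{eq:fisher}, after integrating out $q_s$
by $\int q_s\dd\mu=1$.  For the last term, \eqref{eq:reverse} gives
\[
  \iint_{B_\rho(z)^2}\rho^2|\nabla\log q_t|^2q_t\dd\mu\dd\mu
  \lesssim\frac{\rho^2}t\,\omega\lesssim A^2\omega.
\]
When $t=\rho^2$, the factor $q_t$ here is comparable to one of the factors
$\omega^{-1}$ in \eqref{eq:F-size}.  This proves \eqref{eq:F-fisher}.
\end{proof}

Put $T=6\rho^2+s$.  The next lemma transfers flatness of $\log k_T$ at any
one nearby pair of points to flatness of $G$.

\begin{lemma}\label{lem:rigidity}
Let $z\in p+\kappa E$ and $x,y\in B_\rho(z)\cap\Omega$.  For all
$v,w\in\R^n$,
\[
  \min\{1,\sd_vG(z)\}\lesssim
  1-\frac{\sqrt{k_T(x+v,y+w)\,k_T(x-v,y-w)}}{k_T(x,y)}.
\]
\end{lemma}

\begin{proof}
Call the right side $d$; we may assume $d<1$.  Set $x_0=x$, $x_7=y$,
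$t_3=s$, and $t_i=\rho^2$ for the other $i\in\{0,\ldots,6\}$.  Then
$f(\bx)=\prod_{i=0}^6k_{t_i}(x_i,x_{i+1})$ has integral $k_T(x,y)$.  Define
$f_\pm$ in the same way with the endpoints $x\pm v$ and $y\pm w$.  Let
$\zeta=(\zeta_1,\ldots,\zeta_6)$ and $J$ be given by Lemma~\ref{lem:PL},
and put $\zeta_0=v$, $\zeta_7=w$.  On $\Omega^6$ let
\[
  R_i=\frac{\sqrt{k_{t_i}(x_i+\zeta_i,x_{i+1}+\zeta_{i+1})\,
                  k_{t_i}(x_i-\zeta_i,x_{i+1}-\zeta_{i+1})}}
           {k_{t_i}(x_i,x_{i+1})},
  \qquad R=J\prod_{i=0}^6R_i.
\]
The equality in Lemma~\ref{lem:PL} says that $\int f(1-R)=d\,k_T(x,y)$.
By \eqref{eq:kernel-concave},
$R_i\leq\exp(-|\zeta_{i+1}-\zeta_i|^2/4t_i)$.  Hence, with
$\zeta-v=(\zeta_i-v)_{i=1}^6$,
\[
     \min\{1,|\zeta-v|^2/\rho^2\}\lesssim1-R.
\]
Put $\widetilde\Phi=\sqrt{\Phi_z(\bx+\zeta-v)\Phi_z(\bx-\zeta+v)}\leq\Phi_z$.
The first and second derivatives of $\sqrt{\Phi_z}$ are $O(\rho^{-1})$ and
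$O(\rho^{-2})$, so $\Phi_z-\widetilde\Phi\lesssim1-R$.

Now apply the inequality in Lemma~\ref{lem:PL} to $g_\pm=\Phi_{z\pm v}F$.
It gives
\[
  Z(z)-\sqrt{Z(z+v)Z(z-v)}\leq\int F\bigl(\Phi_z-\widetilde\Phi R^2\bigr)
  \lesssim\int_{B_\rho(z)^6}F(1-R).
\]
On $B_\rho(z)^6$, \eqref{eq:q3}, \eqref{eq:F-size}, and \eqref{eq:Z-size}
show that
\[
  \frac f{k_T(x,y)}\asymp\omega^{-5}q_s(x_3,x_4)\prod_{i=1}^6u(x_i)^2
  \gtrsim\frac F{Z(z)}.
\]
Since $1-R\geq0$, we conclude that $1-e^{-\sd_vG(z)/2}\lesssim d$.
\end{proof}

\section{Flat directions and the critical exponent}\label{sec:flat}

Let $\pi_i$ be the orthogonal projection onto $\spn(e_i,\ldots,e_n)$.  The
sets
\[
     S(\delta)=\{v:\|v\|\leq A^2,\ \sd_vG(p)\leq\delta\}
\]
are convex and symmetric, and $tS(\delta)\subset S(t\delta)$ for
$0\leq t\leq1$.  Let $\delta_i$ be the infimum of those $\delta\geq h$ for
which $\pi_iS(\delta)$ contains the closed ball of radius $\kappa L_i/8$
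about the origin in $\spn(e_i,\ldots,e_n)$.  By \eqref{eq:Z-size},
$\delta_i\leq C$.  Set
\[
   \xi_i=\min\{1,\max\{h,\rho/L_i\}\},\qquad
   I=\{i:\rho\leq\kappa L_i,\ \delta_i>h\}.
\]

\subsection{One inequality for each axis}

\begin{proposition}\label{prop:system}
For every $i\in I$,
\begin{equation}\label{eq:system}
   \delta_i\prod_{k\in I,\ k<i}
   \min\Bigl\{1,\max\Bigl\{\frac{\delta_i}{\delta_k},\xi_k\Bigr\}\Bigr\}
   \lessapprox\xi_i^2.
\end{equation}
\end{proposition}

\begin{proof}
Put $a=\kappa L_i$.  Since $\delta_i>h$, there is a unit vector
$\theta\in\spn(e_i,\ldots,e_n)$ such that $\theta\cdot v\leq a/8$ on
$S(\delta_i/2)$.  Define $\Sigma_\pm=B_{a/2}(p\pm a\theta)\cap A^2E$ and
\[
  \widetilde k(x,y)=\sup\bigl\{\sqrt{k_T(x+v,y+w)k_T(x-v,y-w)}:
       x\pm v\in\Sigma_\pm,\ w\in\R^n\bigr\},
\]
with $\sup\emptyset=0$.  This kernel is log-concave and is at most $k_T$.
Every admissible $v$ satisfies $\|v\|\leq A^2$ and $\theta\cdot v\geq a/2$.

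\emph{Step 1: the defect is small on average.}  Let
$Q=p+\frac\kappa4E_{L_i}$.  We claim that
\begin{equation}\label{eq:average}
   \int_Q\int u(x)(k_T-\widetilde k)(x,y)\dd x\dd y
   \lessapprox\xi_i^2\,\omega(L_i).
\end{equation}
Let $N$ be the integer part of $\min\{h^{-2},a^2/(16A^2T)\}$, so that
$1/(N+1)\lessapprox\xi_i^2$.  If $N=0$, the claim follows from
$\int u(x)k_T(x,y)\dd x=u(y)\leq1$.  Otherwise define
\[
\begin{aligned}
  f_\pm^0&=1_{\Sigma_\pm}u,&\qquad
  f_\pm^{m+1}(x)&=1_{\Sigma_\pm}(x)\int k_T(x,y)f_\pm^m(y)\dd y,\\
  g^0&=u,&g^{m+1}(x)&=\int\widetilde k(x,y)g^m(y)\dd y.
\end{aligned}
\]
By induction, the Pr\'ekopa--Leindler inequality gives
\[
   g^m\Bigl(\frac{x_++x_-}2\Bigr)\geq\sqrt{f_+^m(x_+)f_-^m(x_-)}
   \qquad(x_\pm\in\R^n).
\]
The ratio $f_\pm^m/u$ is the probability that the diffusion lies in
$\Sigma_\pm$ at the times $0,T,\ldots,mT$.  For $m\leq N$ and the starting
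point $y\pm a\theta$, $y\in Q$, \eqref{eq:tail} bounds this probability
below by $1-Ch^{-2}e^{-cA^2}\geq1/2$.  Thus $g^m\geq c$ on $Q$.  On the
other hand, the following sum telescopes:
\[
  \sum_{m=1}^N\iint u(x)(k_T-\widetilde k)(x,y)g^m(y)\dd x\dd y
  =\int u\,(g^1-g^{N+1})\lesssim\omega(L_i).
\]
The last bound holds because $g^1\leq u$ and $g^1$ is supported in
$\overline{B_{a/2}(p)}$.  This proves \eqref{eq:average}.

\emph{Step 2: the defect is large near a section.}  Put
\[
   S'=\tfrac14S(\delta_i/2)\cap\tfrac\kappa8E_{L_i},\qquad
   Y=S'+\tfrac\kappa8E_\rho,
\]
so that $p+Y\subset Q$.  Let $b\in S'$ and let $v$ be admissible.  Since
$p\pm v/2$ is the midpoint of $p+b\pm v$ and $p-b$,
\[
    \sd_{v/2}G(p)\leq\tfrac12\sd_vG(p+b)+\sd_bG(p).
\]
The left side exceeds $\delta_i/2$, because $\theta\cdot v/2>a/8$, and
$\sd_bG(p)\leq\delta_i/8$.  Hence $\sd_vG(p+b)\geq\delta_i/2$.  By
Lemma~\ref{lem:rigidity}, $k_T-\widetilde k\gtrsim\delta_ik_T$ on
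$B_\rho(p+b)^2$.  Using \eqref{eq:q3}, we see that the inner integral in
\eqref{eq:average} is at least $c\delta_i$ for every $y\in p+Y$.  Therefore
\begin{equation}\label{eq:Y}
        \delta_i|Y|\lessapprox\xi_i^2\,\omega(L_i).
\end{equation}

\emph{Step 3: the volume of $Y$.}  For $k\geq i$, the set $S(2\delta_i)$
contains a vector $v$ with $\pi_iv=\frac18\kappa L_ie_k$, and
$cA^{-2}v\in S'$.  For $k<i$, the set $S(2\delta_k)$ contains a vector $v$
with $\pi_kv=\frac18\kappa L_ke_k$, and
$cA^{-2}\min\{1,\delta_i/\delta_k\}v\in S'$.  For $k<i$ we may use instead
the vector $\frac18\kappa\min\{\rho,L_k\}e_k\in Y$.  Any such choice of $n$
vectors forms a triangular matrix.  As $Y$ is convex and symmetric,
\[
   |Y|\gtrsim A^{-2n}\omega(L_i)\prod_{k<i}
   \min\Bigl\{1,\max\Bigl\{\frac{\delta_i}{\delta_k},\frac\rho{L_k}\Bigr\}\Bigr\}.
\]
The factors with $k\notin I$ are at least $\kappa$.  In the others,
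$\rho/L_k$ may be replaced by $\xi_k$, since $\delta_i/\delta_k\gtrsim h$.
Together with \eqref{eq:Y}, this gives \eqref{eq:system}.
\end{proof}

\subsection{The extremal problem}

\begin{lemma}\label{lem:LP}
Suppose that $d_0,\ldots,d_m$ and $y_0,\ldots,y_m$ are nonnegative and
\begin{equation}\label{eq:LP}
   2y_j\leq d_j+\sum_{i<j}\min\{(d_j-d_i)_+,y_i\}\qquad(0\leq j\leq m).
\end{equation}
Then $d_m\geq\beta_{m+2}\,y_m$.
\end{lemma}

\begin{proof}
If $d_m=0$, then $y_m=0$.  Otherwise normalize $d_m=1$.  Indices $i<m$ with
$d_i\geq1$ do not contribute to the inequalities with $d_j\leq1$, and they
may be discarded because $\beta_n$ decreases.  Extending each sum to all
indices only weakens \eqref{eq:LP}, and only the terms with $d_i<d_j$ are
nonzero.  We may therefore reorder so that $0\leq d_0\leq\cdots\leq d_m=1$.
Increasing $y_0,y_1,\ldots$ in turn, we may assume equality in
\eqref{eq:LP}.  Then $y_j=y(d_j)$, where
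\[
     2y(t)=t+\sum_i\min\{(t-d_i)_+,y_i\}.
\]

It remains to maximize $y_m$ as a function of $(d_0,\ldots,d_{m-1})$ on a
simplex.  Prescribing the signs of all the numbers $d_i+y_i-d_j$, $i<j$,
divides the simplex into finitely many polytopes, on each of which all the
$y_j$ are affine.  The maximum is attained at a vertex of one of them.  At
such a vertex, let $a_1<\cdots<a_\ell$ be the distinct values of the $d_i$
in $(0,1)$, with multiplicities $m_1,\ldots,m_\ell$, and let
$a_{\ell+1}=1$.  For each $\nu\leq\ell$, at most one relation
$a_\nu+y(a_\nu)=a_{\nu'}$ holds.  If fewer than $\ell$ relations held, we
could move $(a_1,\ldots,a_\ell)$ in two opposite directions while
preserving them, which is impossible at a vertex.  So the map
$t\mapsto t+y(t)$ sends $\{a_1,\ldots,a_\ell\}$ into
$\{a_2,\ldots,a_{\ell+1}\}$.  It is strictly increasing, and therefore
\[
    a_{\nu+1}=a_\nu+y(a_\nu),\qquad
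    2y(a_{\nu+1})=(m_\nu+3)\,y(a_\nu).
\]
The ratios $b_\nu=a_\nu/y(a_\nu)$ thus satisfy
\begin{equation}\label{eq:chain}
      b_1=2,\qquad b_{\nu+1}=\frac{2(1+b_\nu)}{m_\nu+3}.
\end{equation}
Since $\sum m_\nu\leq m$, \eqref{eq:beta} gives
$1/y_m=b_{\ell+1}\geq\beta_{m+2}$.
\end{proof}

\begin{proposition}\label{prop:basis}
For every $\rho>0$ there is a basis $v_1,\ldots,v_n$ with
$\|v_k\|\leq\kappa$ and the following properties.  Every $\eta$ equals
$\sum b_kv_k$ with $|b_k|\lesssim A^{2n}\|\eta\|$, and
\[
   \mathcal C_\rho(bv_k)\lessapprox h^{1+\alpha_n}
   \qquad\hbox{whenever }|b|\lessapprox h.
\]
\end{proposition}

\begin{proof}
If $\rho\leq\kappa L_1$, take $v_k=\kappa L_ke_k$.  For
$\|\eta\|\leq\kappa$ the balls $B_\rho(p\pm\eta)$ lie in $\Omega$.  A
Brownian bridge of duration $s$ with endpoints in $B_{\rho/4}(p\pm\eta)$
leaves $B_\rho(p\pm\eta)$ with probability at most $Ce^{-cA^2}$.  Hence
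$k_s^\eta\geq(1-Ce^{-cA^2})k_s$ in \eqref{eq:cost}, which is more than
enough.

If $\rho>\kappa L_1$, then $I$ has at most $n-1$ elements.  For $i\in I$
put $y_i=\log(1/\xi_i)$ and $d_i=CA+\log(1/\delta_i)$, with $C$ large.  The
inequalities \eqref{eq:system} become \eqref{eq:LP}, and
Lemma~\ref{lem:LP} gives
\begin{equation}\label{eq:delta}
          \delta_k\lessapprox\xi_k^{\alpha_n}
\end{equation}
for $k\in I$.  For $k\notin I$, either $\xi_k\geq\kappa$ or $\delta_k=h$,
so \eqref{eq:delta} holds as well.

Let $v_k$ be $\kappa A^{-2}$ times a vector $v\in S(2\delta_k)$ with
$\pi_kv=\frac18\kappa L_ke_k$.  The triangular form of this basis gives the
bound on the $b_k$, and $|v_k|\leq L_k$.  The function
$g(\sigma)=G(p+\sigma v_k)$ is convex, and its slope increases by at most
$4\delta_k$ on $[-\frac12,\frac12]$.  For $|b|\leq\frac14$ it follows that
\[
   \sd_bg(0)\lesssim\delta_k|b|,\qquad
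   \int_{-1/4}^{1/4}\sd_bg(\sigma)\dd\sigma\lesssim\delta_kb^2.
\]
So there is $\sigma$, with $|\sigma|\leq\frac14\min\{1,\rho/L_k\}$, for which
\[
  \sd_bg(\sigma)\lesssim\delta_k\min\bigl\{|b|,\,b^2\max\{1,L_k/\rho\}\bigr\}
  \lessapprox\frac{\delta_kh^2}{\xi_k}\lessapprox h^{1+\alpha_n}.
\]
The last step uses \eqref{eq:delta}, $\xi_k\geq h$, and $\alpha_n\leq1$.
Apply Lemma~\ref{lem:cost} with $z=p+\sigma v_k$.
\end{proof}

\section{The uniform estimate}\label{sec:proof}

\begin{proof}[Proof of \eqref{eq:main} for $\alpha<\alpha_n$]
Fix $\eps>0$; constants may now depend on $\eps$.  Put
$u^\eta(x)=\sqrt{u(x+\eta)u(x-\eta)}\leq u(x)$ and
\[
   M_r(\eta;z)=\frac1{\omega(r)}\int_{B_r(z)}\bigl(u^2-(u^\eta)^2\bigr),
   \qquad M_r(H)=\sup_{\|\eta\|\leq H}M_r(\eta;p).
\]
For $r=0$ we take the limit.  The integrand is $u^2(1-e^{-\sd_\eta W})$.
Convexity gives $\sd_\eta W\leq\sum_k\sd_{n\eta_k}W$ if
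$\eta=\eta_1+\cdots+\eta_n$, and so
\begin{equation}\label{eq:triangle}
        M_r(\eta;p)\leq\sum_kM_r(n\eta_k;p).
\end{equation}
We give two ways of increasing $r$ and a bound for large $r$.  Throughout,
$H\lessapprox h$.

\emph{A diffusion step.}  Given $r>0$, let $\sqrt s=h^{-\eps}r$,
$r'=A\sqrt s$, and $\rho=4r'$.  Since $u=\int k_s(\cdot,y)u(y)\dd y$,
Cauchy--Schwarz gives $u^\eta\geq\int k_s^\eta(\cdot,y)u^\eta(y)\dd y$.
Hence
\[
  (u-u^\eta)(x)\leq\int k_s(x,y)(u-u^\eta)(y)\dd y
                 +\int(k_s-k_s^\eta)(x,y)u(y)\dd y.
\]
Multiply by $u(x)/\omega(r)$ and integrate over $B_r(p)$.  By
\eqref{eq:tail}, the points $y\notin B_{r'}(p)$ contribute
$O(e^{-cA^2})$.  Using \eqref{eq:q2} in the first integral and
\eqref{eq:cost} in the second, we obtain
\[
  M_r(\eta;p)\lessapprox M_{r'}(\eta;p)+h^{-n\eps}\mathcal C_\rho(\eta)+h^2.
\]
Decompose $\eta$ in the basis of Proposition~\ref{prop:basis}, and apply
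this to each term of \eqref{eq:triangle}.  The result is
\begin{equation}\label{eq:step}
   M_r(H)\lessapprox M_{r'}(CA^{2n}H)+h^{1+\alpha_n-n\eps},
   \qquad r'=Ah^{-\eps}r.
\end{equation}

\emph{Crossing a gap.}  Put $L_0=0$, and suppose that
$L_i\leq r<r':=h^2L_{i+1}$.  By \eqref{eq:fisher} and Cauchy--Schwarz,
$z\mapsto M_r(\eta;z)$ is $C$-Lipschitz on $p+\kappa E$ for the norm
$\|\cdot\|$.  Average it over $z=p+w$, where
$w\in\spn(e_{i+1},\ldots,e_n)$ and $|w|\leq r'$.  These vectors satisfy
$\|w\|\leq h^2$, and $\omega(r')/\omega(r)=(r'/r)^{n-i}$.  Thus
\begin{equation}\label{eq:gap}
         M_r(H)\lesssim M_{2r'}(H)+h^2.
\end{equation}
This includes $r=0$ by passing to the limit.

\emph{The largest scale.}  If $r\geq L_n$, then \eqref{eq:fisher}, applied
to a ball containing $\Omega$, gives
\begin{equation}\label{eq:top}
  M_r(\eta;p)\leq\frac1{2\omega(r)}\int_{\R^n}
      \bigl(u(x+\eta)-u(x-\eta)\bigr)^2\dd x\lesssim\|\eta\|^2.
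\end{equation}

Start with $r=0$ and $H=h$.  Use \eqref{eq:gap} whenever it applies, and
\eqref{eq:step} otherwise, until $r\geq L_n$.  The first is used at most
$n$ times.  The second is used only when $h^2L_i\leq r<L_i$ for some $i$,
hence at most $n(1+2/\eps)$ times.  The number of steps is therefore
independent of $h$ and $\Omega$, and $H\lessapprox h$ throughout.  With
\eqref{eq:top} we arrive at $M_0(h)\lessapprox h^{1+\alpha_n-n\eps}$.  For
small $h$ this says that
\[
   \sd_\eta W(p)\leq Ce^{CA}h^{1+\alpha_n-n\eps}\qquad(\|\eta\|=h).
\]
Choosing $n\eps<\alpha_n-\alpha$ proves \eqref{eq:main}.
\end{proof}

\section{Sharpness}\label{sec:sharpness}

\begin{lemma}\label{lem:thin}
If \eqref{eq:main} holds with an exponent $\alpha$ for all bounded convex
domains in $\R^n$, then it holds for all the potentials in
Theorem~\ref{thm:potential}.  If it holds at the maximum points of the
domains, it holds at the origin for even potentials.
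\end{lemma}

\begin{proof}
Let $\psi$ and $e_0$ be the ground state and the lowest eigenvalue of
$-\Delta+V$.  Put $g=1-\eps^2V/2$, and consider the bounded convex domain
\[
     \Omega_\eps=\{(\eps t,x)\in\R\times\R^{n-1}:|t|<\tfrac\pi2g(x)\}.
\]
In the variables $(t,x)$, its $L^2$-normalized ground state $v_\eps$
minimizes
\[
      \eps^{-2}\int(v_t^2-v^2)+\int|\nabla_xv|^2.
\]
The test functions $\cos(t/g)\chi(x)$, $\chi\in C_c^\infty$, show that the
minimum is at most $e_0+o(1)$.  Let $v^\perp$ be the component of $v$
orthogonal to $\cos(t/g)$ on each fiber.  The functional is at least
\[
      \int\bigl(|\nabla_xv|^2+Vv^2\bigr)+3\eps^{-2}\int(v^\perp)^2.
\]
Since $e_0$ is simple and isolated, $v_\eps$ converges in $L^2$ to a
multiple of $\psi(x)\cos t$ on $\{|t|<\pi/2\}$.  By log-concavity the
convergence is locally uniform, and the maxima and the half-level sets
converge.  The estimate \eqref{eq:main} is affinely invariant, and
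$\|\cdot\|$ is equivalent to the norm with unit ball $K-K$.  So
\eqref{eq:main} passes to the limit, and we restrict it to $t=0$.  If $V$
is even, every $v_\eps$ has its maximum at the origin.
\end{proof}

This proves the positive part of Theorem~\ref{thm:potential}.  It also
reduces both negative statements to the construction of even potentials.
The harmonic oscillator excludes $\alpha>1$, so it remains to exclude
$\alpha>\beta_n$ when $n\geq6$.

By \eqref{eq:beta}, there are positive integers $m_1,\ldots,m_\ell$ with
sum $n-2$ for which \eqref{eq:chain} gives $b_{\ell+1}=\beta_n$.  Put
$m_{\ell+1}=1$, and write $x=(x^1,\ldots,x^{\ell+1})\in\R^{n-1}$ with
$x^\nu\in\R^{m_\nu}$.  For a large number $R_1$ define
\[
   R_{\nu+1}=R_\nu^{(m_\nu+3)/2},\qquad
   \sigma_\nu=R_\nu^{-3}\prod_{i<\nu}R_i^{m_i},\qquad
   V(x)=\max_{1\leq\nu\leq\ell+1}\sigma_\nu(|x^\nu|-1)_+.
\]
Then $\sigma_{\nu+1}R_{\nu+1}=\sigma_\nu$, and comparison with
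\eqref{eq:chain} gives $\sigma_\nu=R_\nu^{-1-b_\nu}$.  For example, when
$n=6$ the blocks have dimensions $1,3,1$, and
\[
   (R_1,R_2,R_3)=(R,R^2,R^6),\qquad
   (\sigma_1,\sigma_2,\sigma_3)=(R^{-3},R^{-5},R^{-11}).
\]
The ground state $\psi=e^{-W}$ is log-concave and radial in each block, and
we normalize it by $\psi(0)=1$.  Let $r_\nu$ be the radius of
$\{\psi>1/2\}$ in the subspace of the $\nu$th block.

\begin{lemma}\label{lem:radii}
One has $r_\nu\gtrsim R_\nu$ for $1\leq\nu\leq\ell+1$.
\end{lemma}

\begin{proof}
Symmetry and log-concavity give
\[
   \psi\leq C\exp\Bigl(-c\sum_i|x^i|/r_i\Bigr),\qquad
   \int\psi^2\asymp\prod_ir_i^{m_i}.
\]
The uncertainty principle and the virial identity in $x^\nu$ yield
\[
   r_\nu^{-2}\int\psi^2\lesssim2\int|\nabla_{x^\nu}\psi|^2
   =\int(x^\nu\cdot\nabla_{x^\nu}V)\,\psi^2.
\]
Almost everywhere, $x^\nu\cdot\nabla_{x^\nu}V\leq\sigma_\nu|x^\nu|$, and it
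vanishes unless the $\nu$th term realizes the maximum defining $V$.  In that
case $|x^i|\leq1+|x^\nu|/R_\nu$ for all $i<\nu$, since
$\sigma_\nu R_\nu\leq\sigma_i$.  Hence
\[
   r_\nu^{-2}\lesssim\sigma_\nu r_\nu(1+r_\nu/R_\nu)^n
                      \prod_{i<\nu}r_i^{-m_i}.
\]
If $r_i\gtrsim R_i$ for all $i<\nu$, this gives
$1\lesssim(r_\nu/R_\nu)^3(1+r_\nu/R_\nu)^n$.  The lemma follows by
induction.
\end{proof}

Let $e$ be the unit vector of the last block, and put $w=\partial_e^2W\geq0$.
Since $V$ is Lipschitz, $W$ has third derivatives in $L^q_{\rm loc}$ for
every finite $q$.  For large $R_1$, Lemma~\ref{lem:radii} and convexity
bound $\nabla W$ on $B_{4n}(0)$.  Since $0\leq V\leq|x|$, the eigenvalue
$e_0$ is bounded as well.  Thus $\Delta W=|\nabla W|^2+e_0-V\leq C$ on this
ball, and $|D^2W\,e|^2\leq w\,\Delta W\leq Cw$.  Differentiating the
equation twice, we find
\[
     -\Delta w+2\nabla W\cdot\nabla w+Cw\geq\partial_e^2V
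     \qquad\hbox{in }B_{4n}(0).
\]
The right side is a nonnegative measure.  It dominates $\sigma_{\ell+1}$
times surface measure on the crease
\[
     \{x^{\ell+1}=1,\ |x^i|<1\hbox{ for all }i\leq\ell\}.
\]
The Green function of the operator on the left is bounded below on
$B_{2n}(0)\times B_{2n}(0)$, so $w\gtrsim\sigma_{\ell+1}$ on $B_{2n}(0)$.
Consequently
\[
    \sd_eW(0)\gtrsim\sigma_{\ell+1}=R_{\ell+1}^{-1-\beta_n},
    \qquad\hbox{while}\qquad\|e\|\lesssim R_{\ell+1}^{-1}
\]
by Lemma~\ref{lem:radii}.  Letting $R_1\to\infty$ contradicts
\eqref{eq:main} for every $\alpha>\beta_n$.  With Lemma~\ref{lem:thin},
this completes the proofs of Theorems~\ref{thm:main}
and~\ref{thm:potential}.

\begin{thebibliography}{99}

\bibitem{AC} B. Andrews and J. Clutterbuck, \emph{Proof of the fundamental
gap conjecture}, J. Amer. Math. Soc. \textbf{24} (2011), 899--916.

\bibitem{BGL} D. Bakry, I. Gentil, and M. Ledoux, \emph{Analysis and
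Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BBN} K. Ball, F. Barthe, and A. Naor, \emph{Entropy jumps in the
presence of a spectral gap}, Duke Math. J. \textbf{119} (2003), 41--63.

\bibitem{Beck1} T. Beck, \emph{The shape of the level sets of the first
eigenfunction of a class of two-dimensional Schr\"odinger operators},
Trans. Amer. Math. Soc. \textbf{370} (2018), 3197--3244.

\bibitem{Beck2} T. Beck, \emph{Uniform level set estimates for ground state
eigenfunctions}, arXiv:1709.02462.

\bibitem{Beck3} T. Beck, \emph{Localization of the first eigenfunction of a
convex domain}, arXiv:1910.04905.

\bibitem{Borell} C. Borell, \emph{Diffusion equations and geometric
inequalities}, Potential Anal. \textbf{12} (2000), 49--71.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the
Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities
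for log concave functions, and with an application to the diffusion
equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

\bibitem{CF} G. Crasta and I. Fragal\`a, \emph{Power-logconcavity of the
Laplacian ground state}, arXiv:2602.24093.

\bibitem{Deng} Z. Deng, \emph{A proof of a conjecture on a P\'olya
functional}, arXiv:2609.13221.

\bibitem{FS} L. Friedlander and M. Solomyak, \emph{On the spectrum of the
Dirichlet Laplacian in a narrow strip}, Israel J. Math. \textbf{170}
(2009), 337--354.

\bibitem{GJ} D. Grieser and D. Jerison, \emph{The size of the first
eigenfunction of a convex planar domain}, J. Amer. Math. Soc. \textbf{11}
(1998), 41--72.

\bibitem{Jerison} D. Jerison, \emph{The diameter of the first nodal line of
a convex domain}, Ann. of Math. (2) \textbf{141} (1995), 1--33.

\bibitem{McCann} R. J. McCann, \emph{A convexity principle for interacting
gases}, Adv. Math. \textbf{128} (1997), 153--179.

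\bibitem{Wang} F.-Y. Wang, \emph{Logarithmic Sobolev inequalities on
noncompact Riemannian manifolds}, Probab. Theory Related Fields
\textbf{109} (1997), 417--424.

\end{thebibliography}

\end{document}
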